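\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,upgreek}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Proj}{\mathsf{\Pi}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sV}{\mathsf{V}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[The Sobolev threshold for barotropic viscous hydrodynamics]{The sharp Sobolev threshold for first-order barotropic causal relativistic viscous hydrodynamics}
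\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the first-order theory of barotropic relativistic viscous fluids of Bemfica, Disconzi, Noronha, and Kovtun in Minkowski space. Bemfica, Disconzi, and Graber proved its local well-posedness in $H^r\times H^{r-1}$ for $r>9/2$, and later work reaches $r>7/2$. We prove local well-posedness for $r>r_*=(1+\sqrt{57})/4=2.137\ldots$ Under an explicit non-degeneracy condition, we also prove norm inflation for $2<r<r_*$. The exponent $r_*$ is therefore sharp, and it exceeds the threshold $2$ of quasilinear wave equations with a single speed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Relativistic fluids with viscosity are used to describe the quark-gluon plasma and the matter in neutron star mergers. A model for such fluids should be causal, stable, and locally well-posed, and the classical models of Eckart and of Landau and Lifshitz are neither causal nor stable. The theory of Bemfica, Disconzi, Noronha, and Kovtun (BDNK) \cite{BDN18,BDN19,Kovtun,BDN22} meets all three requirements without introducing variables beyond those of a perfect fluid. We refer to \cite{Disconzi} for a survey.

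Solutions of the BDNK equations were first constructed in Gevrey spaces \cite{BDN18,BDN19}. Sobolev data were treated in \cite{BDRS} for conformal fluids, and by Bemfica, Disconzi, and Graber \cite{BDG} for barotropic fluids, with density and velocity in $H^r$, $r>9/2$. Baryon current and gravity were included in \cite{BDN22}, and conservative formulations on general backgrounds are analyzed in \cite{Patel}. The theory of strongly hyperbolic first-order systems \cite{Taylor91,DS}, applied to a reduction whose unknowns include first derivatives of the fluid variables, requires $r>7/2$. This is also the range of the small data global results of Sroczinski \cite{Sroczinski} and of Freist\"uhler and Sroczinski \cite{FS}. All of these works use energy estimates and Sobolev embedding, a method whose natural limit is $r>5/2$ \cite{HKM}.

More is known for quasilinear wave equations in three space dimensions. Bahouri and Chemin \cite{BC} went below $5/2$ by means of Strichartz estimates, and Tataru \cite{Tataru} reached $r>13/6$. The linear estimates behind this exponent are sharp for general rough metrics \cite{ST02}. Using the fact that the metric solves a wave equation with respect to itself, Klainerman and Rodnianski \cite{KR} went further, and Smith and Tataru \cite{ST05} obtained $r>2$, which is optimal by an example of Lindblad \cite{Lindblad}. This structure is absent when there are several wave speeds, as in the BDNK equations or in elasticity. For elastic waves, the analogue of Lindblad's example is due to An, Chen, and Yin \cite{ACYin}. An analogue of the Smith--Tataru theorem was proved by An, Chen, and Yu \cite{ACYu} for special materials, with additional regularity for the slower wave.

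One might expect the threshold for the BDNK equations to be $2$ as well. We show that it is $(1+\sqrt{57})/4$, which lies strictly between $2$ and $13/6$. The obstruction is that a slow wave can form a waveguide which prevents a fast wave from dispersing. To our knowledge, this exponent has not appeared before for any hyperbolic system.

\section{Equations of motion and statement of the results}

Let $\Sigma$ be $\bR^3$ or $\bT^3=(\bR/2\pi\mathbb Z)^3$, and let $g$ be the Minkowski metric on $\bR\times\Sigma$. The unknowns are the energy density $\varepsilon>0$ and the future-pointing four-velocity $u$. With $\Proj_{\alpha\beta}=g_{\alpha\beta}+u_\alpha u_\beta$, the energy-momentum tensor is
\[
\mathcal T_{\alpha\beta}=(\varepsilon+A_1)u_\alpha u_\beta+(P+A_2)\Proj_{\alpha\beta}-2\upeta\upsigma_{\alpha\beta}+u_\alpha Q_\beta+u_\beta Q_\alpha ,
\]
where
\begin{align*}
A_1&=\upchi_1\frac{u^\alpha\partial_\alpha\varepsilon}{\varepsilon+P}+\upchi_2\partial_\alpha u^\alpha, &
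Q_\alpha&=\uplambda\Big(\frac{c_s^2\,\Proj^\mu_\alpha\partial_\mu\varepsilon}{\varepsilon+P}+u^\mu\partial_\mu u_\alpha\Big),\\
A_2&=\upchi_3\frac{u^\alpha\partial_\alpha\varepsilon}{\varepsilon+P}+\upchi_4\partial_\alpha u^\alpha, &
\upsigma_{\alpha\beta}&=\tfrac12\big(\Proj^\mu_\alpha\partial_\mu u_\beta+\Proj^\mu_\beta\partial_\mu u_\alpha-\tfrac23\Proj_{\alpha\beta}\partial_\mu u^\mu\big).
\end{align*}
The pressure $P$, its derivative $c_s^2=P'$, and the transport coefficients $\upeta,\uplambda,\upchi_1,\dots,\upchi_4$ (always in upright type) are smooth positive functions of $\varepsilon$. The equations of motion are
\begin{equation}\label{E:EOM}
\partial_\alpha\mathcal T^{\alpha\beta}=0,\qquad u^\alpha u_\alpha=-1 .
\end{equation}
Put $\upzeta=\upchi_4-\frac43\upeta$. The squares of the characteristic speeds are $\beta_0=\upeta/\uplambda$ and the roots $\beta_\pm$ of
\begin{equation}\label{E:beta}
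\uplambda\upchi_1\beta^2-\big(\uplambda c_s^2\upchi_2+\uplambda\upchi_3+\upchi_2\upchi_3-\upchi_1\upzeta\big)\beta+\uplambda c_s^2\upzeta=0 .
\end{equation}
We assume throughout that, for all $\varepsilon>0$,
\begin{equation}\label{E:H}
0<\beta_0\le1,\qquad 0<\beta_-<\beta_+\le1 .
\end{equation}
This is a restatement of the inequalities assumed in \cite[Theorem 2.1]{BDG}. Fix a constant $\bar\varepsilon>0$, eliminate $u^0$ by means of the constraint, and set
\[
U=\big(\log(\varepsilon/\bar\varepsilon),u^1,u^2,u^3\big),\qquad r_*=\frac{1+\sqrt{57}}4 .
\]
We write $\|\cdot\|_r$ for the $H^r$ norm, $\nabla$ for spatial derivatives, $\partial$ for spacetime derivatives, and $L^pL^q$ for $L^p_tL^q_x$.

\begin{theorem}\label{T:LWP}
Assume \eqref{E:H}, and let $r>r_*$ and $R>0$. There is $t_0>0$ such that, for all data $(U,\partial_tU)|_{t=0}$ of norm at most $R$ in $H^r(\Sigma)\times H^{r-1}(\Sigma)$, equations \eqref{E:EOM} have a solution with
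\[
U\in\bigcap_{j=0}^2C^j([0,t_0],H^{r-j}),\qquad \|\partial U\|_{L^2L^\infty}\le1 .
\]
It is unique among solutions in $C^0H^r\cap C^1H^{r-1}$ with $\partial U\in L^1L^\infty$, and it depends continuously on the data in $C^0H^r\cap C^1H^{r-1}$. Higher Sobolev regularity of the data persists on $[0,t_0]$.
\end{theorem}

\begin{theorem}\label{T:IP}
Assume \eqref{E:H}, and suppose that at $\varepsilon=\bar\varepsilon$ we have $\beta_0\ne\beta_+$ and
\begin{equation}\label{E:ND}
(\varepsilon+P)(\uplambda+\upchi_2)\frac{d\beta_+}{d\varepsilon}+2(1-\beta_+)(\upchi_1\beta_\pm+\uplambda c_s^2)\neq0\quad\text{for both signs}.
\end{equation}
Let $2<r<r_*$ and $\delta_0>0$. Then \eqref{E:EOM} has a smooth solution on $[0,t_0]\times\Sigma$, with $0<t_0\le\delta_0$ and $U$ compactly supported, such that
\[
\|U(0)\|_r+\|\partial_tU(0)\|_{r-1}\le\delta_0,\qquad \|U(t_0)\|_r+\|\partial_tU(t_0)\|_{r-1}\ge1/\delta_0 .
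\]
\end{theorem}

Some comments are in order. The condition $\partial U\in L^1L^\infty$ is automatic for $r>5/2$, so Theorem \ref{T:LWP} contains the theorem of \cite{BDG}, without its analyticity assumption. Under the hypotheses of Theorem \ref{T:IP}, the statement of Theorem \ref{T:LWP} is false for every $r<r_*$, because a bound on $\|\partial U\|_{L^2L^\infty}$ excludes norm inflation (Proposition \ref{P:Energy}). We do not settle the case $r=r_*$.

Condition \eqref{E:ND} holds whenever $\beta_+<1$ and $d\beta_+/d\varepsilon\ge0$, in particular for conformal fluids with subluminal speeds. For example, $P=\varepsilon/3$, $\upchi_1=\upchi_2=12\upeta$, $\upchi_3=\upchi_4=4\upeta$, $\uplambda=6\upeta$ give $\beta_0=1/6$ and $\beta_\pm=(4\pm\sqrt{10})/9$, and both theorems apply.

The exponent arises as follows. A slow wave of frequency $\mu$ and unit $H^r$ norm can focus along an entire fast ray. There it changes the fast speed by $\mu^{1-r}$ in a tube of width $1/\mu$. This tube traps fast waves of frequency $\lambda$ if $\lambda^2\mu^{1-r}\ge\mu^2$. A trapped packet of unit $H^r$ norm and dimensions $\lambda^{-1}\times\mu^{-1}\times\mu^{-1}$ has gradient $\lambda^{3/2-r}\mu$. This can be large precisely when $(r-\frac32)(r+1)<2$, that is, when $r<r_*$.

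Section \ref{S:IP} turns this picture into a proof of Theorem \ref{T:IP}. The guide is a version, generated by the fluid itself, of the linear counterexample of Smith and Tataru \cite{ST02}. We modulate it in time so that the compression caused by the packet accumulates, as in quasi-phase matching in optics \cite{ABDP}. A test wave of much higher frequency then converts compression into norm growth, as in the work of Bourgain and Li \cite{BL}.

The main step toward Theorem \ref{T:LWP} is the Strichartz estimate of Section \ref{S:Strichartz}. We use wave packets and count their overlaps, following \cite{Smith,ST05}, on short time intervals, following \cite{BC,Tataru}. Here, however, each ray has its own partition of time, determined by a maximal function along the ray in the spirit of \cite{CDL}. The average number of intervals is controlled by a bilinear estimate of Klainerman--Machedon type \cite{KM}, which we prove by an interaction Morawetz argument (compare \cite{CKSTT,PV}).

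\section{A new system of equations}

After subtracting the constant value of $\mathcal T$ at $U=0$, equations \eqref{E:EOM} become four equations for four unconstrained unknowns,
\begin{equation}\label{E:Sys}
\partial_\alpha\cF^\alpha(U)=0,\qquad \cF^\alpha(U)=A^{\alpha\beta}(U)\partial_\beta U+E^\alpha(U),
\end{equation}
with $A^{\alpha\beta}$, $E^\alpha$ smooth and $E^\alpha(0)=0$. We will see that $A^{00}$ is invertible. To a solution $\psi$ of
\begin{equation}\label{E:Lin}
\partial_\alpha\big(A^{\alpha\beta}(U)\partial_\beta\psi+g^\alpha\big)=0
\end{equation}
we associate $\mathsf p=A^{0\beta}\partial_\beta\psi+g^0$ and $Z=(\psi,\la D\ra^{-1}\mathsf p)$, where $D=-\ii\nabla$. Then
\begin{equation}\label{E:First}
\partial_t\psi=B^j\partial_j\psi+C\mathsf p+f^0,\qquad
\partial_t\mathsf p=\partial_i\big(B^{ij}\partial_j\psi+C^i\mathsf p+f^i\big),
\end{equation}
where the $f^\alpha$ are linear in $(g^\alpha)$ and all coefficients are smooth functions of $U$. We write the principal part of this system as $\partial_tZ+\ii\mathcal A(U,D)Z$, with $\mathcal A(U,\xi)$ homogeneous of degree one in $\xi$.

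We use \eqref{E:Lin} in two ways. First, a solution of \eqref{E:Sys} solves \eqref{E:Lin} with $\psi=U$ and $g^\alpha=E^\alpha(U)$. For $s\ge2$ we have $H^s\cdot H^{s-1}\subset H^{s-1}$. Hence $(U,\partial_tU)\mapsto Z$ is a homeomorphism $H^s\times H^{s-1}\to H^s$ which fixes $0$ and, like its inverse, preserves bounded sets. We may thus prescribe $Z(0)$ as data.

Second, let $\bar U$ be an approximate solution, in the sense that $\partial_\alpha\cF^\alpha(\bar U)=\partial_\alpha G^\alpha$, and put $\bar Z=(\bar U,\la D\ra^{-1}(\cF^0(\bar U)-G^0))$. Then $\psi=U-\bar U$ solves \eqref{E:Lin} with
\begin{equation}\label{E:Diff}
g^\alpha=\big(A^{\alpha\beta}(U)-A^{\alpha\beta}(\bar U)\big)\partial_\beta\bar U+E^\alpha(U)-E^\alpha(\bar U)+G^\alpha ,
\end{equation}
and the associated variable is $Z-\bar Z$.

\section{Diagonalization}

Let $M(U,\Xi)=A^{\alpha\beta}\Xi_\alpha\Xi_\beta$, where $\Xi=(\tau,\xi)$. Put $\mathfrak a=u^\alpha\Xi_\alpha$ and $\mathfrak b^\alpha=\Proj^{\alpha\beta}\Xi_\beta$. For $j\in\{0,+,-\}$ the quadratic form $\mathfrak a^2-\beta_j|\mathfrak b|^2$ has signature $(+,-,-,-)$, and it is positive on $dt$ by \eqref{E:H}. Its zeros are therefore $\tau=-a_j(U,\xi)$ and $\tau=a_j(U,-\xi)$, where
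\begin{equation}\label{E:a}
a_j(U,\xi)=\mathsf v_j(U)\cdot\xi+\sqrt{\mathsf h_j(U)(\xi,\xi)},\qquad \mathsf h_j\text{ positive definite}.
\end{equation}
Let $\cS$ be the list of the six symbols $a_j(U,\xi)$ and $-a_j(U,-\xi)$.

\begin{proposition}\label{P:Diag}
The matrix $A^{00}$ is invertible. There are complementary projections $\pi_a(U,\xi)$, $a\in\cS$, smooth for $\xi\neq0$ and homogeneous of degree zero, such that $\mathcal A=\sum_{a\in\cS}a\,\pi_a$.
\end{proposition}

\begin{proof}
Work in the rest frame of $u$. Use as variables $\delta\varepsilon/(\varepsilon+P)$, the component of $\delta u$ along $\mathfrak b$, and its two components orthogonal to $\mathfrak b$. From the formula for $\mathcal T$, the matrix $M$ becomes
\begin{equation}\label{E:Block}
\begin{pmatrix}\upchi_1\mathfrak a^2+\uplambda c_s^2|\mathfrak b|^2&(\uplambda+\upchi_2)\mathfrak a|\mathfrak b|\\
(\uplambda c_s^2+\upchi_3)\mathfrak a|\mathfrak b|&\uplambda\mathfrak a^2+\upzeta|\mathfrak b|^2\end{pmatrix}
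\oplus(\uplambda\mathfrak a^2-\upeta|\mathfrak b|^2)I_2 .
\end{equation}
By \eqref{E:beta}, the first block has determinant $\uplambda\upchi_1\prod_\pm(\mathfrak a^2-\beta_\pm|\mathfrak b|^2)$. Thus $A^{00}=M(U,dt)$ is invertible.

At a root $\tau=-a$ with $\xi\ne0$, both $\mathfrak a$ and $\mathfrak b$ are nonzero. For $j=\pm$ the first block has rank one there, and its kernel is a smooth line bundle. For $j=0$ the second block vanishes, which gives a smooth plane bundle. The map $\be\mapsto(\be,\ii|\xi|^{-1}A^{0\beta}\Xi_\beta\be)$ sends these six bundles to eigenvectors of $\mathcal A$ with eigenvalue $a$. Two roots can coincide only if they come from different blocks. Hence the images are independent, and their dimensions add up to $8$.
\end{proof}

The next lemma is uniform even where two of the speeds coincide.

\begin{lemma}\label{L:Trans}
For $U$ in a compact set, $a,a'\in\cS$, and unit vectors $\xi,\eta$, we have
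$|\partial_\xi a(U,\xi)-\partial_\xi a'(U,\eta)|\gtrsim|\xi\wedge\eta|$.
\end{lemma}

\begin{proof}
Changing the signs of $\xi$ and $\eta$, we may take $a=a_j$ and $a'=a_k$. Let $d$ be the left side. In the rest frame, the vector $(1,\partial_\xi a_j)$ is proportional to $(\mathfrak a,-\beta_j\mathfrak b)$, so its squared speed relative to $u$ is $\beta_j$. The squared relative speed of $(1,v)$ is a smooth function on $\{|v|\le1\}$, so $|\beta_j-\beta_k|\lesssim d$. Since \eqref{E:a} depends smoothly on $(u,\beta_j)$, we get $|\partial_\xi a_j(U,\xi)-\partial_\xi a_j(U,\eta)|\lesssim d$. By \eqref{E:a}, this implies $|\xi-\eta|\lesssim d$.
\end{proof}

\section{Energy estimates}

\subsection{Preliminaries}
Fix a radial cutoff $\chi$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For dyadic $\lambda$ let $P_{\le\lambda}=\chi(D/\lambda)$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$, and let $\tilde P_\lambda$ be a wider annular cutoff with $\tilde P_\lambda P_\lambda=P_\lambda$. A function has \emph{frequency $\lambda$} if its spatial Fourier transform is supported in $|\xi|\sim\lambda$. We write $\hat\xi=\xi/|\xi|$ and
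\[
b(t)=1+\|\partial U(t)\|_{L^\infty}.
\]
In this section, constants depend on $U$ only through $\sup|U|$.

Symbols are quantized with $x$ on the left, and they are tacitly cut off to $|\xi|\sim\lambda$ when they act at frequency $\lambda$. Expansion in spherical harmonics writes a smooth homogeneous symbol $p(U,\xi)$ as a rapidly convergent sum of products $f(U)m(\xi)$. For $m\in C_c^\infty$, the commutator $[m(D/\lambda),f(U)]$ has norm $O(b/\lambda)$ on $L^2$, as one sees from its kernel. Hence, at frequency $\lambda$, products and adjoints of operators $p(U,D)$ are given by products and adjoints of symbols, with relative error $O(b/\lambda)$. We also use the Kato--Ponce and Calder\'on--Coifman--Meyer estimates \cite[\S3.6]{Taylor91}: for a multiplier $Q$ with symbol in $S^s_{1,0}$,
\begin{equation}\label{E:Comm}
\|[Q,f]h\|_0\lesssim
\begin{cases}\|f\|_{W^{1,\infty}}\|h\|_{s-1}+\|f\|_s\|h\|_{L^\infty},&s>0,\\
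\|f\|_{W^{1,\infty}}\|h\|_{-1},&s=0.\end{cases}
\end{equation}

\subsection{Main estimates}
For $\lambda\ge2$ and $a\in\cS$ put $Z_{a,\lambda}=\tilde P_\lambda\pi_a(U,D)P_\lambda Z$. Then $\sum_aZ_{a,\lambda}=P_\lambda Z$ and $\sum_a\|Z_{a,\lambda}\|_0\sim\|P_\lambda Z\|_0$.

\begin{proposition}\label{P:Energy}
Let $U$ be bounded, let $b\in L^1$, and let $Z\in C^0H^s$ be associated with a solution of \eqref{E:Lin}. Suppose either that $s=0$, or that $s\ge2$, $\psi=U$, and $g^\alpha=E^\alpha(U)$. Then
\begin{gather}
\sum_{a,\lambda}\lambda^{2s}\|(\partial_t+\ii a(U,D))Z_{a,\lambda}\|_0^2\lesssim\big(b\|Z\|_s+\|g\|_s\big)^2,\label{E:Half}\\
\|Z(t)\|_s\lesssim\|Z(0)\|_s+\int_0^t\big(b\|Z\|_s+\|g\|_s\big)\,dt'.\label{E:En}
\end{gather}
In the second case, $\|Z(t)\|_s\le C\exp(C\int_0^tb)\|Z(0)\|_s$.
\end{proposition}

\begin{proof}
Apply $P_\lambda$ and $P_\lambda\la D\ra^{-1}$ to the two equations in \eqref{E:First}, and move the multipliers past the coefficients. This gives $(\partial_t+\ii\mathcal A(U,D))P_\lambda Z=R_\lambda$. We estimate the commutators by \eqref{E:Comm}, with $h=\nabla\psi$ or $\mathsf p$ and with $Q=\sum\pm\lambda^sP_\lambda$ or $\sum\pm\lambda^sP_\lambda\la D\ra^{-1}\partial_i$. In the second case we use $\|h\|_{L^\infty}\lesssim b$ and the Moser estimate $\|f(U)-f(0)\|_s\lesssim\|U\|_s$. Averaging over the signs bounds $\sum\lambda^{2s}\|R_\lambda\|_0^2$ by the right side of \eqref{E:Half}. The same bound holds for $\|\partial_tP_{\le1}Z\|_0^2$.

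Now apply $\tilde P_\lambda\pi_a(U,D)$. Since $\pi_a\mathcal A=a\pi_a$ and $\partial_t\pi_a=O(b)$, we obtain \eqref{E:Half}. As $a$ is real, $a(U,D)-a(U,D)^*=O(b)$. Differentiating $\|P_{\le1}Z\|_0^2+\sum\lambda^{2s}\|Z_{a,\lambda}\|_0^2$ gives \eqref{E:En}. The last claim follows from Gr\"onwall's inequality.
\end{proof}

\section{Strichartz estimates}\label{S:Strichartz}

In this section $\Sigma=\bR^3$, and $I=[0,t_0]$ with $t_0\le1$. For $a\in\cS$ put
\[
\|\phi\|_{X_a}=\|\phi\|_{L^\infty L^2}+\|(\partial_t+\ii a(U,D))\phi\|_{L^2L^2}.
\]
The notation $A\lessapprox B$ means that $A\le C_\delta\lambda^\delta B$ for every $\delta>0$.

\begin{proposition}\label{P:Str}
Let $U$ be an $H^\infty$ solution of \eqref{E:Sys} on $I$ with $\|Z\|_{L^\infty H^{r_*}}+\|b\|_{L^2}\le C_0$. If $a\in\cS$ and $\phi$ has frequency $\lambda\ge2$, then
\[
\|\phi\|_{L^2L^\infty}\lessapprox\lambda^{r_*-1}\|\phi\|_{X_a},
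\]
with constants that depend on $U$ only through $C_0$.
\end{proposition}

We may assume that $\lambda$ is large, that $\|\phi\|_{X_a}=1$, and, by complex conjugation, that $a$ has the form \eqref{E:a}. We write $a(x,\xi)$ for $a(U(t,x),\xi)$. Note that $U(t)$ is bounded in $C^{1/2}$. Let $\sigma=2(r_*-2)=0.2749\ldots$, so that $\sigma^2+7\sigma=2$. Choose $T\sim\lambda^{-\sigma}$ so that the following numbers are dyadic:
\[
\mu=(\lambda/T)^{1/2}\sim\lambda^{0.637\ldots},\qquad \Lambda=\lambda T\sim\lambda^{0.725\ldots},\qquad \iota=\mu/\lambda=\Lambda^{-1/2}.
\]
We will use the relations
\begin{equation}\label{E:Par}
\mu^{3-r_*}\sim T^{-2},\qquad \lambda\iota^2=\mu\iota=T^{-1},\qquad \mu T^3\le1,\qquad 1\le\Lambda/\mu\le\iota^{-1/3}.
\end{equation}

\subsection{A bilinear estimate}

\begin{lemma}\label{L:Bil}
Let $\lambda^{1/2}\le\nu\le\lambda$, $\lambda^{-1/10}\le\theta\lesssim1$, and $\rho=\nu\theta$. Let $w$ have frequency $\nu$, with $\|w\|_{X_{a'}}\le1$ for some $a'\in\cS$. Let $m(\xi,\eta)$ be supported where $|\xi|\sim\lambda$, $|\eta|\sim\nu$, $|\hat\xi\wedge\hat\eta|\gtrsim\theta$, and satisfy $|\partial_\xi^\alpha\partial_\eta^\beta m|\lesssim(\lambda\theta)^{-|\alpha|}\rho^{-|\beta|}$. Then $\Psi=\phi(t,x)w(t,y)$ satisfies
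\[
\big\|\la\rho(x-y)\ra^{-1}m(D_x,D_y)\Psi\big\|_{L^2(I\times\bR^6)}^2\lessapprox(\rho\theta^2)^{-1}.
\]
\end{lemma}

\begin{proof}
Let $\hbar=\lambda^{-\delta}$ with $0<\delta<1/10$, so that $\hbar\rho\theta^2\gg1$. Let $S$ be the class of bounded symbols for which each derivative in $x,y,\xi,\eta$ costs at most $\hbar\lambda\theta$, $\hbar\rho$, $(\lambda\theta)^{-1}$, $\rho^{-1}$, respectively. After a dilation, this is the standard semiclassical class $S(1)$ with parameter $\hbar$. Put
\[
p=a(P_{\le\hbar\lambda\theta}U(x),\xi)+a'(P_{\le\hbar\rho}U(y),\eta),\qquad v=\partial_\xi p-\partial_\eta p ,
\]
with the two terms of $p$ cut off to $|\xi|\sim\lambda$ and $|\eta|\sim\nu$. Since $\|U-P_{\le N}U\|_{L^\infty}\lesssim b/N$,
\begin{equation}\label{E:Psi}
\|\Psi\|_{L^\infty L^2}\le1,\qquad\|(\partial_t+\ii\Op(p))\Psi\|_{L^1L^2}\lesssim(\hbar\theta)^{-1}.
\end{equation}
We have $\partial_xp\in\lambda bS$, $\partial_yp\in\nu bS$, $\partial_{\xi,\eta}p\in S$, $\partial^2_{\xi,\eta}p\in\nu^{-1}S$, and $\Op(p)-\Op(p)^*=O(b)$. Because $U\in C^{1/2}$ and $\hbar\rho\theta^2\ge1$, all derivatives of $v/\theta$ of positive order obey the bounds defining $S$.

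Using cutoffs in $v/\theta$, write $m=m_0+\sum_{i,\pm}m_{i,\pm}$. Here $|v|\le4c\theta$ on the support of $m_0$, and $\pm v_i\ge c\theta$ on that of $m_{i,\pm}$, for a small constant $c$. All pieces belong to $S$, and their first derivatives in $t,x,y$ belong to $b\theta^{-1}S$.

The truncations change $U$ by $O((\hbar\rho)^{-1/2})\ll\theta$. So on the support of $m_0$, Lemma \ref{L:Trans} gives $|U(x)-U(y)|\gtrsim\theta$, and hence $|x-y|\gtrsim\theta^2$. The contribution of $m_0$ is thus $O((\rho\theta^2)^{-2})$, which is acceptable.

The other pieces are all treated like $\Psi_1=\Op(m_{1,+})\Psi$. By the symbol bounds above, the commutator of $\partial_t+\ii\Op(p)$ with $\Op(m_{1,+})$ has norm $O(b/\theta)$. Thus $\Psi_1$ satisfies \eqref{E:Psi} up to constants. Let $H=\arctan(\hbar\rho(x_1-y_1))$ and $\mathsf w=\la\hbar\rho(x_1-y_1)\ra^{-1}$. The calculus with order function $\mathsf w$ gives
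\[
\ii[\Op(p),H]=\hbar\rho\,\mathsf w\Op(v_1+\mathsf r)\,\mathsf w,\qquad \mathsf r\in\hbar\theta S .
\]
Choose a smooth $F\ge c/4$ with $F(s)=s$ for $s\ge c/2$ and $F$ constant for $s\le0$. When acting on $\mathsf w\Psi_1$, we may replace $v_1$ by $\theta F(v_1/\theta)$ with error $O(\hbar^\infty)$. The sharp G\aa rding inequality, whose error involves only derivatives of the symbol, now yields
\[
\re\big(\ii[\Op(p),H]\Psi_1,\Psi_1\big)\ge\tfrac c8\hbar\rho\theta\|\mathsf w\Psi_1\|_0^2-O(\hbar^\infty).
\]
Integrating $\frac d{dt}(H\Psi_1,\Psi_1)$ over $I$ gives $\hbar\rho\theta\|\mathsf w\Psi_1\|^2_{L^2L^2}\lesssim(\hbar\theta)^{-1}$. This suffices, because $\mathsf w\ge\la\rho(x-y)\ra^{-1}$ and $\delta$ is arbitrary.
\end{proof}

\subsection{The regularized symbol}
We smooth $a$ in $x$, more strongly in the directions orthogonal to $\xi$. For dyadic $\nu,\rho$ define
\[
\bar a(\cdot,\xi)=\chi\Big(\frac{D\wedge\hat\xi}\mu\Big)P_{\le\Lambda}a(\cdot,\xi),\qquad
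a_{\nu,\rho}(\cdot,\xi)=\Big[\chi\Big(\frac{D\wedge\hat\xi}\rho\Big)-\chi\Big(\frac{2D\wedge\hat\xi}\rho\Big)\Big]P_\nu a(\cdot,\xi).
\]
Let $\nabla^\perp$ be the part of $\nabla_x$ orthogonal to $\xi$. For $|\xi|=1$ we have
\begin{gather}
|\partial_\xi^\alpha(\bar a-a)|\lesssim\iota(\Lambda/\mu)^{\max(1,|\alpha|)},\label{E:abar1}\\
\mu|\partial_\xi(\bar a-a)|+|\nabla\bar a|+|\partial_\xi\nabla^\perp\bar a|+\mu^{-1}|\nabla\nabla^\perp\bar a|\lesssim b .\label{E:abar2}
\end{gather}
To see this, differentiate $\bar a(x,\xi)=\int(P_{\le\Lambda}a)(x+\mu^{-1}\hat\xi\wedge h,\xi)\check\chi(h)\,dh$. For \eqref{E:abar1} use the $C^{1/2}$ bound. For \eqref{E:abar2} use the Lipschitz bound and Bernstein's inequality in the plane $\xi^\perp$.

By \eqref{E:Par} and \eqref{E:abar1}, $\bar a-a$ is small in $C^2_\xi$, and $|\partial_\xi^\alpha\bar a|\lesssim\iota^{2-|\alpha|}$ for $|\alpha|\ge2$. In particular, \eqref{E:a} implies
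\begin{equation}\label{E:Convex}
\bar a(x,\omega)-\omega\cdot\partial_\xi\bar a(x,\omega')\sim|\omega-\omega'|^2,\qquad\omega,\omega'\in S^2 .
\end{equation}
Let $Q_\omega=\chi((D/|D|-\omega)/\iota)\tilde P_\lambda$, where we take $\tilde P_\lambda\phi=\phi$. Let $\tilde Q_\omega$ be a similar cutoff to a sector that is larger by a fixed large factor.

\begin{lemma}\label{L:V}
We have $\|(a-\bar a)(x,D)^*\phi\|_{L^2L^2}\lessapprox T^{-1}$. Moreover, there is a function $V(t,y,\omega)\ge0$ such that $V(y,\omega)\lesssim\la\mu(y-y')\ra V(y',\omega)$,
\begin{equation}\label{E:VL2}
\|V\tilde Q_\omega\phi\|_{L^2(dt\,dy\,d\omega)}\lessapprox\iota T^{-2},
\end{equation}
and, whenever $|\omega'-\omega|\le\iota$ and $h\perp\omega'$,
\begin{equation}\label{E:VLip}
|\nabla^\perp\bar a(y'+h,\omega')-\nabla^\perp\bar a(y',\omega')|\lesssim\la\mu(y-y')\ra V(y,\omega)|h| .
\end{equation}
\end{lemma}

\begin{proof}
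Call $(\nu,\rho)$ \emph{transversal} if $\nu\le\Lambda$ and $\nu^{1/2}/T<\rho\le4\nu$. For such a pair, $\nu\ge\lambda^{1/2}$ and $\theta=\rho/\nu\ge\lambda^{-1/10}$. Every nonzero $a_{\nu,\rho}$ with $\nu\le\Lambda$ and $\rho>\mu$ comes from a transversal pair.

\emph{Step 1.} Fix a transversal pair and a small constant $c$. Let $\kappa$ run over a maximal $c\theta$-separated subset of $S^2$. Let $\phi_\kappa$ be a smooth Fourier cutoff of $\phi$ to $|\hat\xi-\kappa|\le10c\theta$, with multiplier equal to $1$ for $|\hat\xi-\kappa|\le5c\theta$. We construct weights $w_\kappa(t,x)$ with $w_\kappa(x)\lesssim\la\rho(x-x')\ra w_\kappa(x')$ and
\begin{gather}
|(\rho^{-1}\nabla^\perp)^j(\theta\partial_\omega)^\alpha a_{\nu,\rho}(x,\omega)|\lesssim w_\kappa(x)\quad\text{for }|\omega-\kappa|\le3c\theta,\ j\le2,\ |\alpha|\le4,\label{E:w1}\\
\sum_\kappa\|w_\kappa\phi_\kappa\|_{L^2L^2}^2\lessapprox\rho^{2-2r_*}.\label{E:w2}
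\end{gather}
Expanding $a$ in spherical harmonics and summing the resulting weights, we need only treat a term whose $x$-dependence is $f(U)$. Let $f_\kappa$ be a smooth Fourier cutoff of $P_\nu f(U)$ to $\rho/8\le|\eta\wedge\kappa|\le8\rho$, with multiplier equal to $1$ for $\rho/4\le|\eta\wedge\kappa|\le4\rho$. Put
\[
w_\kappa(x)^2=\nu\rho^2\int\la\rho(x-y)\ra^{-2}|f_\kappa(y)|^2dy .
\]
The function in \eqref{E:w1} is obtained from $f_\kappa$ by a bump multiplier adapted to a $\nu\times\rho\times\rho$ box. So \eqref{E:w1} follows from the Cauchy--Schwarz inequality.

Write $P_\nu f(U)=\Delta^{-1}\partial_iP_\nu(f'(U)\partial_iU)$ and apply \eqref{E:Comm}. This gives
\[
P_\nu f(U)=\tilde P_\nu(f'(U)P_\nu U)+e,\qquad\|e\|_{L^2L^2}\lesssim\nu^{-1-r_*}.
\]
Insert $P_\nu Z=\sum_{a'}Z_{a',\nu}$. By \eqref{E:Half}, the first term is a sum of six functions whose $X_{a'}$ norms are $O(\nu^{-r_*})$. Apply Lemma \ref{L:Bil} to each of them with $m=\sum_\kappa\pm m_\kappa$, where $m_\kappa$ is the product of the cutoffs defining $\phi_\kappa$ and $f_\kappa$, and average over the signs. For $e$ it suffices to use Plancherel's theorem and $\nu^{-2}\lesssim(\rho\theta^2)^{-1}$. The left side of \eqref{E:w2} is therefore
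\[
\lessapprox\nu\rho^2(\rho\theta^2)^{-1}\nu^{-2r_*}=\nu^{3-2r_*}\rho^{-1}\lesssim\rho^{2-2r_*}.
\]

\emph{Step 2.} We have $a-\bar a=(1-P_{\le\Lambda})a+\sum_{\nu\le\Lambda,\,\rho>\mu}a_{\nu,\rho}$. The first term gives an operator of norm $O(\lambda b/\Lambda)=O(b/T)$. Split each $a_{\nu,\rho}$ by a partition of unity into sectors $|\hat\xi-\kappa|\le2c\theta$. The adjoints of the pieces have boundedly overlapping output frequencies. They turn frequencies by angles $O(\rho/\lambda)\ll\theta$, so each acts only on $\phi_\kappa$. Expand a piece in a Fourier series in $\xi$ on a $\lambda\times\lambda\theta\times\lambda\theta$ box. By \eqref{E:w1}, the $n$th coefficient is $O(\la n\ra^{-4}\lambda w_\kappa(x))$. Thus \eqref{E:w2} and \eqref{E:Par} give
\[
\|a_{\nu,\rho}(x,D)^*\phi\|_{L^2L^2}\lessapprox\lambda\rho^{1-r_*}\le\lambda\mu^{1-r_*}\sim T^{-1}.
\]
There are $O(\log^2\lambda)$ pairs, so the first claim follows.

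\emph{Step 3.} For each transversal pair, let $\kappa(\omega)$ be a point of the net nearest to $\omega$. Set
\[
V(y,\omega)=T^{-2}b\log\lambda+\sum_{(\nu,\rho)\text{ transversal},\ \rho\le\mu}\rho^2w_{\kappa(\omega)}(y).
\]
For fixed $\nu$, the remaining pieces of $\bar a$ add up to a function of size $O(b/\nu)$ with $|\eta\wedge\hat\xi|\lesssim\nu^{1/2}/T$ on its Fourier support. Its second derivatives in the plane $\xi^\perp$ are $O(T^{-2}b)$, and the same holds for $P_{\le1}\bar a$. For a transversal piece, use \eqref{E:w1} with $j=2$ if $\rho|h|\le1$, and with $j=1$ otherwise. Together with the slow variation of $w_\kappa$, this proves \eqref{E:VLip}.

The symbol of $(\tilde Q_\omega)_\omega$, regarded as a function with values in $L^2(d\omega)$, has $k$th derivatives $O(\iota\mu^{-k})$. Between cubes of side $1/\mu$ at distance $d$, this operator therefore has norm $O(\iota\la\mu d\ra^{-N})$ for every $N$. For $\rho\le\mu$, Schur's test gives $\|w_\kappa\tilde Q_\omega\phi_\kappa\|_{L^2(dy\,d\omega)}\lesssim\iota\|w_\kappa\phi_\kappa\|_0$. Since $\tilde Q_\omega\phi=\tilde Q_\omega\phi_{\kappa(\omega)}$, \eqref{E:VL2} follows from \eqref{E:w2} and $\rho^{3-r_*}\le\mu^{3-r_*}\sim T^{-2}$.
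\end{proof}

\subsection{Counting rays}
A \emph{ray} is a solution $z=(y,\omega)\in\bR^3\times S^2$ of
\[
\dot y=\partial_\xi\bar a(y,\omega),\qquad\dot\omega=-\nabla^\perp\bar a(y,\omega).
\]
Rays are projections of Hamiltonian trajectories along which $|\frac d{dt}\log|\xi||\lesssim b$. By Liouville's theorem, their flow preserves $dz=dy\,d\omega$ up to bounded factors. Let $L=\lambda^\delta$ with $\delta>0$ small. Write $z\sim x$ if $|x-y|\le L/\mu$ and $|\omega\cdot(x-y)|\le L/\lambda$. Put
\[
\mathsf n(t,z)=L^3\big(T^{-1}b(t)+TV(t,z)\big),
\]
and call a ray \emph{good} on $[s,t]$ if $\int_s^t\mathsf n(t',z(t'))\,dt'\le1$.

\begin{lemma}\label{L:Count}
For $x_1,x_2\in\bR^3$, the rays that are good on $[s,t]$ and satisfy $z(s)\sim x_1$ and $z(t)\sim x_2$ form a set of measure $\lesssim L^4(\lambda\mu^2)^{-1}(1+\lambda|t-s|)^{-1}$.
\end{lemma}

\begin{proof}
Let $\tau=t-s$, and let $\mathcal B$ be the set of final directions $\omega(t)$ of these rays. For each direction, the positions $y(t)$ fill a volume $O(L^3/(\lambda\mu^2))$. So it suffices to show that $|\mathcal B|\lesssim L/(\lambda\tau)$. Along a good ray,
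\begin{equation}\label{E:Good}
\tau\le\int_s^tb\le TL^{-3},\qquad\int_s^tV\le T^{-1}L^{-3}.
\end{equation}

For two rays $z,z'$ put $d=|y-y'|$, $\alpha=|\omega-\omega'|$, and $m=\omega\cdot(y-y')$, so that $y'-y=h-m\omega$ with $h\perp\omega$. Let $V_z$ be the supremum of $|\nabla^\perp\bar a(y+k,\omega)-\nabla^\perp\bar a(y,\omega)|/|k|$ over $k\perp\omega$. By Euler's identity,
\[
\dot m=\mathcal C-\big[\bar a(y',\omega)-\bar a(y,\omega)-h\cdot\nabla^\perp\bar a(y,\omega)\big],\qquad\mathcal C=\bar a(y',\omega)-\omega\cdot\partial_\xi\bar a(y',\omega').
\]
Here $\mathcal C\sim\alpha^2$ by \eqref{E:Convex}. From \eqref{E:abar2} we get
\begin{equation}\label{E:ODE}
|\dot d|\lesssim\alpha+b(d+\mu^{-1}),\qquad|\dot\alpha|\lesssim V_zd+b(\mu|m|+\alpha),\qquad|\dot m-\mathcal C|\lesssim V_zd^2+b|m| .
\end{equation}

\emph{Step 1.} For $z$ in our set, let $\tilde z$ be the ray with $\tilde z(s)=(x_1,\omega(s))$. We claim that the pair $(z,\tilde z)$ satisfies
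\[
d\le2L/\mu,\qquad\alpha\le\iota,\qquad|m|\le2L/\lambda\qquad\text{on }[s,t].
\]
Indeed, $V_z\lesssim V(z)$ by \eqref{E:VLip}. As long as the three bounds hold, \eqref{E:Par}, \eqref{E:Good}, and \eqref{E:ODE} show that $d,\alpha,m$ change by at most $O(L^{-1})$ times $\mu^{-1},\iota,\lambda^{-1}$, respectively. The claim follows by continuity. Now \eqref{E:VLip} gives $\int_s^tV_{\tilde z}\lesssim T^{-1}L^{-2}$. Also, $p=x_2-\tilde y(t)$ satisfies $|p|\le3L/\mu$ and $|\omega(t)\cdot p|\le3L/\lambda$.

\emph{Step 2.} Apply \eqref{E:ODE} to two such rays $\tilde z,\tilde z'$, for which $d(s)=m(s)=0$. With $\alpha_*=\sup_{[s,t]}\alpha$, we obtain in turn
\[
d\lesssim\tau\alpha_*+\mu^{-1},\qquad\int_s^tV_{\tilde z}d^2\lesssim L^{-2}(\tau\alpha_*^2+\lambda^{-1}),\qquad|m|\lesssim\tau\alpha_*^2+\lambda^{-1}.
\]
If $\alpha_*\le T$, these bounds and $\mu T^3\le1$ give $\int|\dot\alpha|\lesssim L^{-2}(\alpha_*+\iota)$. If $\alpha_*>T$, the same estimate follows from $|\dot\alpha|\lesssim b$. Hence $\alpha\ge\alpha_*/2-\iota$ on all of $[s,t]$. Integrating the last inequality in \eqref{E:ODE}, we find
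\[
\tilde\omega(t)\cdot(p'-p)=m(t)\ge c\tau\alpha_*^2-C/\lambda .
\]
Choose one ray for each $\omega\in\mathcal B$. By Step 1, and since $\iota/\mu=1/\lambda$ and $\tau\iota^2\le1/\lambda$, we conclude that
\begin{equation}\label{E:Supp}
\omega\cdot p(\omega')\ge c\tau|\omega-\omega'|^2-CL/\lambda,\qquad|\omega\cdot p(\omega)|\le CL/\lambda\qquad(\omega,\omega'\in\mathcal B).
\end{equation}

\emph{Step 3.} Project $\mathcal B$ radially onto the faces of $[-1,1]^3$, and let $\mathcal B'$ be its part in one face. Then \eqref{E:Supp} holds on $\mathcal B'$ with other constants. On the plane of that face define
\[
\Psi(\zeta)=\inf_{\zeta'\in\mathcal B'}\big(\zeta\cdot p(\zeta')-c\tau|\zeta-\zeta'|^2\big).
\]
Then $|\Psi|\le CL/\lambda$ on $\mathcal B'$, and $\Psi+c\tau|\zeta|^2$ is concave. In polar coordinates about the maximum point of $\Psi$, with radius $\varrho$, we thus have $\partial_\varrho\Psi\le-2c\tau\varrho$. Integrating $\varrho\,d\varrho$ shows that $\{|\Psi|\le CL/\lambda\}$ has area $O(L/(\lambda\tau))$.
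\end{proof}

\subsection{Proof of Proposition \ref{P:Str}}
Let $k_\omega$ be the kernel of $Q_\omega$. For $z=(y,\omega)$ put $k_z(x)=k_\omega(x-y)$ and $F(t,z)=Q_\omega\phi(t,y)=(\phi(t),k_z)$. Let
\[
K(x,z)=\lambda\mu^2\big(1+\lambda|\omega\cdot(x-y)|+\mu|x-y|\big)^{-N},
\]
with $N$ as large as we wish. Then $\|F(t)\|_{L^2(dz)}\lesssim\iota$. Since $\int Q_\omega\phi\,d\omega$ equals $\phi$ times a constant of size $\iota^2$, and $F(\cdot,\omega)$ has Fourier support in a $\lambda\times\mu\times\mu$ box,
\begin{equation}\label{E:Repr}
|\phi(t,x)|\lesssim\iota^{-2}\int K(x,z)|F(t,z)|\,dz .
\end{equation}

We first estimate the derivative $\dot F$ along rays. By Lemma \ref{L:V}, $f=(\partial_t+\ii\bar a(x,D)^*)\phi$ satisfies $\|f\|_{L^2L^2}\lessapprox T^{-1}$. We have $\dot F=Q_\omega f+(\phi,e_z)$, where $e_z=(\partial_t+\ii\bar a(x,D))k_{z(t)}$. Put $h=x-y$. Since $k_\omega(h)$ is invariant under simultaneous rotations of $h$ and $\omega$,
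\[
\partial_tk_z=-\dot y\cdot\nabla k_z-(\omega\cdot h)\,\dot\omega\cdot\nabla k_z+(\dot\omega\cdot h)\,\omega\cdot\nabla k_z .
\]
The symbol $\bar a(x,\xi)-\xi\cdot\partial_\xi\bar a(x,\omega)$ vanishes to second order at $\hat\xi=\omega$. By \eqref{E:abar1}, its product with the symbol of $Q_\omega$ is $\lambda\iota^2=T^{-1}$ times a bump function adapted to the same box. Thus $\ii\bar a(x,D)k_z=\partial_\xi\bar a(x,\omega)\cdot\nabla k_z+O(T^{-1}K)$. The components of $\nabla k_z$ along and orthogonal to $\omega$ are $O(\lambda K)$ and $O(\mu K)$. Using \eqref{E:abar2}, we get
\[
e_z=\big[\bar a(x,\omega)-\bar a(y,\omega)-h\cdot\nabla^\perp\bar a(y,\omega)\big]\,\omega\cdot\nabla k_z+O\big((T^{-1}+b)K\big).
\]
By \eqref{E:VLip}, the bracket is $O(V(z)|h|^2+b|\omega\cdot h|)$. Hence $|e_z|\lesssim(T^{-1}+b+TV(z))K$. The Fourier support of $\bar a$ in $x$ also gives $\tilde Q_\omega e_z=e_z$, so $(\phi,e_z)=(\tilde Q_\omega\phi,e_z)$. The slow variation of $V$, Young's inequality, and \eqref{E:VL2} now yield
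\begin{equation}\label{E:F}
\|\dot F\|_{L^2(dt\,dz)}+\|\mathsf nF\|_{L^2(dt\,dz)}\lessapprox L^3\iota T^{-1}.
\end{equation}

Label the rays by their initial points $z$. Cut $I$ into consecutive intervals $J_n(z)$ on which $\mathsf n$ has integral $1$ along the ray; on the last interval the integral may be smaller. Let $c_n(z)=\sup_{J_n(z)}|F(t,z(t))|$. Then $c_n^2\le\int_{J_n}(\mathsf n|F|^2+2|F\dot F|)\,dt$, except that for the last interval we add $|F(t_0,z(t_0))|^2$. By \eqref{E:F},
\[
\sum_n\int c_n(z)^2dz\lessapprox L^3\iota^2T^{-1}.
\]
Fix a measurable curve $x(t)$. Define $n(t,z)$ by $t\in J_{n(t,z)}(z)$, and consider the operator
\[
(\mathcal Kc)(t)=\lambda\mu^2\int_{\{z(t)\sim x(t)\}}c_{n(t,z)}(z)\,dz
\]
from $\ell^2_nL^2_z$ to $L^2(I)$. The kernel of $\mathcal K\mathcal K^*$ at $(s,t)$ involves only rays with $n(s,z)=n(t,z)$, and these are good between $s$ and $t$. By Lemma \ref{L:Count}, the kernel is $O(L^4\lambda\mu^2(1+\lambda|t-s|)^{-1})$. Hence $\|\mathcal K\|^2\lesssim L^4\mu^2\log\lambda$. For large $N$, \eqref{E:Repr} gives $|\phi(t,x(t))|\lesssim\iota^{-2}(\mathcal Kc)(t)+1$. Since the curve is arbitrary,
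\[
\|\phi\|_{L^2L^\infty}^2\lessapprox L^7\iota^{-2}\mu^2T^{-1}\sim L^7\lambda^{2+\sigma}=L^7\lambda^{2(r_*-1)}.
\]
As $L=\lambda^\delta$ with $\delta$ arbitrary, the proof is complete.\qed

\section{Local existence and uniqueness}

\subsection{Smooth solutions}

\begin{lemma}\label{L:Smooth}
Data in $H^\infty(\bR^3)$ give a local $H^\infty$ solution of \eqref{E:Sys}, which continues as long as $\int b\,dt$ stays finite. Two such solutions whose data agree on a ball of radius $R$ agree at time $t$ on the concentric ball of radius $R-C_1t$. Here $C_1$ depends only on their $L^\infty$ norms.
\end{lemma}

\begin{proof}
Introduce unknowns $X_\alpha$ in place of $\partial_\alpha U$, and consider the $20$ equations
\[
u^\alpha\partial_\alpha U=u^\alpha X_\alpha,\qquad u^\alpha(\partial_\alpha X_i-\partial_iX_\alpha)=0,\qquad A^{\alpha\beta}\partial_\alpha X_\beta=F(U,X),
\]
where the last group is \eqref{E:Sys} written out. If $\mathfrak a\ne0$, the kernel of the principal symbol consists of the vectors $(0,\Xi\otimes\be)$ with $M\be=0$. So $dt$ is noncharacteristic, and the proof of Proposition \ref{P:Diag} provides smooth eigenbundles of total rank $8$. The root $\mathfrak a=0$ is distinct from the others. There the kernel is defined by $8$ linear conditions, so its dimension is at least $12$, hence exactly $12$.

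The system is thus smoothly diagonalizable with real eigenvalues, and so symmetrizable. Such a system has a local $H^\infty$ solution, which continues while its $H^3$ norm is bounded \cite[\S5.2]{Taylor91}. The one-form $\mathsf C=X-dU$ satisfies $i_u\mathsf C=0$ and $i_ud\mathsf C=0$. Its Lie derivative along $u$ therefore vanishes, and $\mathsf C=0$ if this holds initially. Proposition \ref{P:Energy} with $s=4$ gives the continuation criterion.

The difference of two solutions solves a linear system with the same type of principal part, to which the proof of \eqref{E:En} with $s=0$ applies. Multiply the difference by $e^{-\gamma|x-x_0|}$, where $x_0$ is the center of the ball. This adds a term of order zero and size $O(\gamma)$. The weighted $L^2$ norm thus grows at most by a factor $Ce^{C_1\gamma t}$, with $C$ independent of $\gamma$. Letting $\gamma\to\infty$ proves the last claim.
\end{proof}

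\subsection{A uniform time of existence}
Let $r>r_*$, and let $U$ be an $H^\infty$ solution on $\bR^3$ with $\|Z(0)\|_r\le R$. Suppose that $\|b\|_{L^2(0,t)}\le1$ for some $t\le1$. Then $|U|\le\|U(0)\|_{L^\infty}+1$. Proposition \ref{P:Energy} gives $\|Z\|_{L^\infty H^r}\le C_R$ and $\|Z_{a,\lambda}\|_{X_a}\le C_R\lambda^{-r}$. Moreover, $b\lesssim1+\|\nabla U\|_{L^\infty}+\|\mathsf p\|_{L^\infty}$. By Proposition \ref{P:Str} and Bernstein's inequality,
\[
\|b\|_{L^2(0,t)}\le C_Rt^{1/2}+C_R\sum_\lambda\min\big(\lambda^{(r_*-r)/2},\,t^{1/2}\lambda^{1/2}\big).
\]
The right side is at most $1/2$ if $t\le t_0(r,R)$. By continuity and Lemma \ref{L:Smooth}, the solution exists on $[0,t_0]$ and satisfies $\|b\|_{L^2}\le1$.

The same conclusion holds on $\bT^3$. Indeed, lift the data to $\bR^3$, cut them off outside $|x|\le10$, and solve. For small $t_0$, Lemma \ref{L:Smooth} shows that the lattice translates of the solution, restricted to $|x|\le9$, fit together to form a periodic solution.

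\subsection{Convergence and continuity}
We now complete the proof of Theorem \ref{T:LWP}. Two solutions $U,\bar U$ in the uniqueness class satisfy
\begin{equation}\label{E:Lip}
\|Z-\bar Z\|_{L^\infty L^2}\le C\|Z(0)-\bar Z(0)\|_0 ,
\end{equation}
by \eqref{E:Diff} and \eqref{E:En}. The constant depends only on the $L^\infty$ norms of $U,\bar U$ and the $L^1L^\infty$ norms of $\partial U,\partial\bar U$. This proves uniqueness.

Given $Z(0)\in H^r$, let $Z^n$ be the smooth solution on $[0,t_0]$ with data $P_{\le2^n}Z(0)$. Put $c_n=\sum_{k\ge0}2^{-|n-k|}\|P_{2^k}Z(0)\|_r$, reading $P_{\le1}$ for $k=0$, so that $(c_n)\in\ell^2$. By \eqref{E:Lip} and Proposition \ref{P:Energy},
\[
\|Z^{n+1}-Z^n\|_{L^\infty L^2}\lesssim2^{-nr}c_n,\qquad\|Z^n\|_{L^\infty H^{r+1}}\lesssim2^nc_n .
\]
Hence $\|P_{2^k}(Z^{n+1}-Z^n)\|_r\lesssim2^{-|k-n|}c_n$. It follows that $Z^n$ converges in $C^0H^r$, and that its limit obeys
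\begin{equation}\label{E:Tail}
\|Z-Z^n\|_{C^0H^r}^2\lesssim\sum_{k\ge n}c_k^2 .
\end{equation}
The limit solves \eqref{E:First} and inherits the bound on $\|\partial U\|_{L^2L^\infty}$. Since $H^{r-1}\cdot H^{r-1}\subset H^{r-2}$, the equation gives $U\in C^2H^{r-2}$. The same argument with a larger index proves persistence of regularity.

As in the Bona--Smith method \cite{BS}, the right side of \eqref{E:Tail} tends to zero uniformly on compact sets of data. For fixed $n$, the map $Z(0)\mapsto Z^n$ is continuous into $C^0H^r$, by interpolation between \eqref{E:Lip} and the $H^{r+1}$ bound. So $Z(0)\mapsto Z$ is continuous.\qed

\section{Ill-posedness below the threshold}\label{S:IP}

We construct solutions on $\bR^3$ supported in $|x|\le2$. These are also solutions on $\bT^3$. Throughout, $t_0\le\delta_0$ is small and fixed, and $\lambda\to\infty$.

\subsection{From approximate to exact solutions}
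We recall a theorem of Tataru \cite[Theorem 1.1]{Tataru}. On a time interval of length at most $1$, let $\mathsf g$ be a uniformly Lorentzian metric with uniformly spacelike time slices and $\|\partial^2\mathsf g\|_{L^1L^\infty}\le\Omega^2$, where $\Omega\ge1$. If $p>2$ and $1/p+1/q=1/2$, then
\[
\||D|^{1-2/p}\phi\|_{L^pL^q}\lesssim\Omega^{1/p}\big(\|\partial\phi\|_{L^\infty L^2}+\|\partial_\alpha(\mathsf g^{\alpha\beta}\partial_\beta\phi)\|_{L^1L^2}\big).
\]
Suppose that $\|W\|_{L^\infty}+\|\partial W\|_{L^2L^\infty}\lesssim1$ and $\|\partial^2W\|_{L^2L^\infty}\lesssim\Omega^2$. Let $\phi$ have frequency $\nu$, and form $X_a$ with $W$ in place of $U$. Since $-a$ is a root of a Lorentzian quadratic form, the pair $(\phi,-\ii\tilde P_\nu a(W,D)\phi)$ solves the first-order form of the corresponding wave equation. The source has size $O(\nu\|\phi\|_{X_a})$ in $L^1(H^1\times L^2)$. Duhamel's formula, the theorem with $p$ close to $2$, and Bernstein's inequality give
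\begin{equation}\label{E:Tat}
\|\phi\|_{L^2L^\infty}\le C_\delta\,\Omega^{1/2}\nu^{1+\delta}\|\phi\|_{X_a}\qquad\text{for all }\delta>0 .
\end{equation}

\begin{lemma}\label{L:Stab}
Let $\delta>0$ and $1\le\Omega\le\lambda$, and put $\mathsf e=\lambda^{-2-\delta}\Omega^{-1/2}$. Let $\bar U,W,G$ be smooth families on $[0,t_0]\times\bR^3$ with $\partial_\alpha\cF^\alpha(\bar U)=\partial_\alpha G^\alpha$, and let $Z(0)$ be a family of data. Assume that
\begin{gather*}
\|(\bar U,W)\|_{L^\infty}+\|\partial(\bar U,W)\|_{L^2L^\infty}+\lambda\|\bar U-W\|_{L^2L^\infty}\lesssim1,\qquad\|\partial^2W\|_{L^2L^\infty}\lessapprox\Omega^2,\\
\|Z(0)-\bar Z(0)\|_0+\|G\|_{L^2L^2}\lessapprox\mathsf e,\qquad\|G\|_{L^2L^\infty}\to0,
\end{gather*}
and that $\|Z(0)\|_k+\|\bar Z\|_{L^\infty H^k}\le C_k\lambda^k$ for all $k\ge0$. Then for large $\lambda$ the solution $U$ with data $Z(0)$ exists on $[0,t_0]$, and
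\[
\|Z-\bar Z\|_{L^\infty L^2}\lesssim\|Z(0)-\bar Z(0)\|_0+\|G\|_{L^2L^2}.
\]
Moreover, $\|U-\bar U\|_{L^\infty}\to0$ and $\lambda\|U-\bar U\|_{L^2L^\infty}+\|\partial(U-\bar U)\|_{L^2L^\infty}\to0$.
\end{lemma}

\begin{proof}
By interpolation, $(U-\bar U)(0)\to0$ uniformly. Work on an interval on which the last quantity in the lemma is at most $1$. There $U$ and $\|b\|_{L^2}$ are bounded. Proposition \ref{P:Energy} and \eqref{E:Diff} give the $L^2$ estimate, and also $\|Z\|_k\le C_k\lambda^k$. So for any $\delta'>0$, the frequencies of $Z-\bar Z$ above $\lambda^{1+\delta'}$ are negligible, and $\|U-\bar U\|_{L^\infty}\to0$ by Bernstein's inequality.

For $\nu\le\lambda^{1+\delta'}$, \eqref{E:Half} gives $\|(Z-\bar Z)_{a,\nu}\|_{X_a}\lessapprox\mathsf e$. Replacing $U$ by $W$ in this norm costs a factor $1+\nu\|U-W\|_{L^2L^\infty}\lesssim\lambda^{\delta'}$. By \eqref{E:Tat},
\[
(\lambda+\nu)\|P_\nu(Z-\bar Z)\|_{L^2L^\infty}\lessapprox\lambda^{3\delta'-\delta}.
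\]
Take $\delta'=\delta/4$ and sum over $\nu$, treating $P_{\le1}$ by Bernstein's inequality. Recover $\partial_t(U-\bar U)$ from \eqref{E:First} and \eqref{E:Diff}. The last quantity in the lemma is thus $o(1)$, and we conclude by continuity and Lemma \ref{L:Smooth}.
\end{proof}

\subsection{The waveguide}
From now on $\Omega=\lambda^\sigma$, $\mu=(\lambda\Omega)^{1/2}$, and $\iota=\mu/\lambda$. Then
\[
\lambda\iota^2=\Omega,\qquad\iota^2=\mu^{1-r_*},\qquad\lambda^2\Omega^{1/2}=\lambda^{r_*},\qquad\lambda\iota^3=\mu^{2-r_*}\le\lambda^{-2/25}.
\]
Let $c_\pm=\beta_\pm(\bar\varepsilon)^{1/2}$ and $c=c_+$. We use coordinates $t$, $y=(x_1,x_2)$, and $z=x_3-ct$, in which the time derivative is $\sL=\partial_t+c\partial_3$. The rescaled variables are
\[
s=c\Omega t,\qquad Y=\mu y,\qquad\vartheta=\lambda z .
\]
A field is \emph{symmetric} if it is invariant under the rotation by $\pi$ about the $x_3$-axis.

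Let $\ell=\partial_Ua_+(0,e_3)$. By the addition law for velocities, $\ell\cdot\delta U=\delta(\beta_+^{1/2})+(1-c^2)\delta u^3$. Let $\be_\pm(\hat\xi)$ be the null vector of $M(0,(-c_\pm,\hat\xi))$ with $\delta u=\hat\xi$. By \eqref{E:Block}, it has
\[
\frac{\delta\varepsilon}{\varepsilon+P}=\frac{(\uplambda+\upchi_2)c_\pm}{\upchi_1\beta_\pm+\uplambda c_s^2}.
\]
Writing $\be_+=\be_+(e_3)$, we see that \eqref{E:ND} says exactly that
\begin{equation}\label{E:ND2}
\Gamma:=\ell\cdot\be_+\ne0,\qquad\ell\cdot\be_-(\hat\xi)\neq0\quad\text{when }\hat\xi_3=c_-/c .
\end{equation}

Define $\varphi(s)$, $\varrho(s)$, and the potential $\sV$ by
\[
\varrho=2+\cos3\varphi,\qquad\varphi'=\varrho^{-2},\qquad\varphi(0)=0,\qquad\sV=\tfrac12\big(\varrho^{-4}-\varrho''/\varrho\big)|Y|^2 .
\]
The functions $\varrho$, $e^{\ii\varphi}$, and $\sV$ have period $9\pi$ in $s$. We write $W\in\mathcal W(m)$ if, for all $j,k\ge0$,
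\[
\|\sL^j\nabla^kW\|_{L^\infty L^2}+\mu^{-1}\|\sL^j\nabla^kW\|_{L^2L^\infty}\lessapprox m\,\Omega^j\mu^k .
\]
We write $G\in\mathcal G(m)$ if $\|\sL^j\nabla^kG\|_{L^2L^2}\lessapprox m\,\Omega^j\mu^k$, and use the same notation for functions of $(t,y)$. The trace of $W$ on $\{z=0\}$ is denoted by $W^\flat$.

\begin{lemma}\label{L:Guide}
There is a symmetric $W\in\mathcal W(\mu^{-r_*})$ on $[0,t_0]$ such that $\partial_\alpha\cF^\alpha(W)=\partial_\alpha G^\alpha$ with $G\in\mathcal G(\lambda^{-3})$, and
\[
\|\ell\cdot W^\flat-c\iota^2\sV\|_{L^2_tL^\infty(|Y|\le\log\lambda)}\lesssim\lambda^{-2}.
\]
Both $W$ and $G$ are supported in $|x|\le1$.
\end{lemma}

\begin{proof}
We work on $|t|\le2t_0$. Let $\chi_1\in C_c^\infty(-2t_0,2t_0)$ equal $1$ on $[0,t_0]$, and let $\chi_2=\chi_1(t)\chi(Y/\log\lambda)$. Write $\partial_\alpha\cF^\alpha(W)=\mathcal LW+\partial_\alpha\mathcal Q^\alpha(W)$, where $\mathcal L$ is the linearization at $0$. By Leibniz's rule, if $W,W'\in\mathcal W(\mu^{-r_*})$ and $W-W'\in\mathcal W(m)$, then
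\begin{equation}\label{E:Q}
\mathcal Q(W)-\mathcal Q(W')\in\mathcal G(\mu^{2-r_*}m).
\end{equation}

For $G$ vanishing near $t=-2t_0$, let $\mathcal DG$ be the retarded solution of $\mathcal LW+\partial_\alpha G^\alpha=0$. The operator $\mathcal D$ commutes with $\sL$ and $\nabla$. By Proposition \ref{P:Energy} and \eqref{E:Tat} for constant coefficients, it maps $\mathcal G(m)$ to $\mathcal W(m)$. Also, $W\in\mathcal W(m)$ implies $\chi_2W^\flat\in\mathcal G(m)$, because $|y|\lessapprox1/\mu$ on the support of $\chi_2$.

Next we produce slow waves with a given trace. By isotropy, the longitudinal part of $\mathcal L$ decouples. In that block $\tau=-c_-|\xi|$ is a simple root of the principal symbol. Perturbing it, we obtain for large $|\xi|$ exact solutions
\[
\mathsf W_\xi=e^{\ii(x\cdot\xi-c_-t|\xi|)-\gamma_-t}\big(\be_-(\hat\xi)+\mathsf r(t,\xi)\big).
\]
Here $\gamma_-$ is a constant, and $\mathsf r$ and its $t$-derivatives are symbols of order $-1$. Write $\xi=(\eta,\xi_3)$ and $\varsigma=c\xi_3-c_-|\xi|$. On $\{z=0\}$ the phase is $t\varsigma+y\cdot\eta$. The map $\xi\mapsto(\varsigma,\eta)$ is bijective, with Jacobian $c-c_-\hat\xi_3\sim1$. For real $g(t,y)\in\mathcal G(m)$ supported in $\operatorname{supp}\chi_2$, put
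\[
\mathcal Eg=\re\int\mathsf W_\xi\,\frac{c-c_-\hat\xi_3}{\ell\cdot\be_-(\hat\xi)}\,\chi\Big(\frac\varsigma{\mu^{1/2}}\Big)\Big(1-\chi\Big(\frac\eta{\mu^{3/4}}\Big)\Big)\,\widehat{e^{\gamma_-t}g}(\varsigma,\eta)\,\frac{d\xi}{(2\pi)^3}.
\]
On the support of the integrand $\hat\xi_3=c_-/c+O(\mu^{-1/4})$, so the denominator is bounded away from zero by \eqref{E:ND2}. Plancherel's theorem and \eqref{E:Tat} give $\mathcal Eg\in\mathcal W(m)$.

Let $\mathcal Rg=\ell\cdot(\mathcal Eg)^\flat-g$. We claim that $\chi_2\mathcal Rg\in\mathcal G(\mu^{-1/4}m)$. By Fourier inversion, $\mathcal Rg$ comes only from the two cutoffs and from $\mathsf r$. The cutoff in $\varsigma$ has a negligible effect, since $\Omega\le\mu^{0.44}$. The frequencies $|\eta|\lesssim\mu^{3/4}$ contribute $\mathcal G(\mu^{-1/4}m)$, since $g$ is supported in $|y|\lessapprox1/\mu$. By the Cauchy--Schwarz inequality, the term with $\mathsf r$ is pointwise $\lessapprox\mu^{-3/4}\mu^{5/4}m$, with the corresponding bounds for derivatives. After multiplication by $\chi_2$ it lies in $\mathcal G(\mu^{-1/2}m)$. This proves the claim.

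By non-stationary phase in $\xi$, $\mathcal Eg$ and its derivatives are $O(\lambda^{-\infty})$ for $|x|\ge8t_0$. We cut $\mathcal Eg$ off there, so that it is supported in $|x|\le9t_0$ and $\mathcal L\mathcal Eg=O(\lambda^{-\infty})$.

Starting from $W_0=G_0=g_0=0$, define
\begin{gather*}
G_{n+1}=\chi_1\mathcal Q(W_n),\qquad g_{n+1}=\chi_2\big(c\iota^2\sV-\ell\cdot(\mathcal DG_{n+1})^\flat-\mathcal Rg_n\big),\\
W_{n+1}=\mathcal DG_{n+1}+\mathcal Eg_{n+1}.
\end{gather*}
We have $g_1\in\mathcal G(\iota^2/\mu)=\mathcal G(\mu^{-r_*})$. By \eqref{E:Q} and induction, $G_{n+1}-G_n$ and $g_{n+1}-g_n$ lie in $\mathcal G(m_n)$, and $W_{n+1}-W_n\in\mathcal W(m_n)$, where $m_n=\mu^{-r_*-n(r_*-2)}$. On $[0,t_0]$,
\[
\partial_\alpha\cF^\alpha(W_n)=\partial_\alpha(G_{n+1}-G_n)^\alpha+O(\lambda^{-\infty}),
\]
and where $\chi_2=1$ we have $\ell\cdot W_n^\flat-c\iota^2\sV=\mathcal R(g_n-g_{n-1})$. Take $W=W_n$ for a large absolute constant $n$, and absorb the $O(\lambda^{-\infty})$ term into $G^0$ by integrating it in time. Each step preserves symmetry and enlarges supports by $O(t_0)$. So the support condition holds when $t_0$ is small.
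\end{proof}

\subsection{The trapped packet}
Fix $0<\delta<\min(1/25,r_*-r)$ and put $h=\lambda^{-\delta}$, so that $\lambda\iota^3\le h^2$. We write $F=\cO(m)$ if, for all $\alpha$ and $n$,
\[
|(\lambda^{-1}\partial)^\alpha F|\lessapprox m\,\mathsf b(t)\la Y\ra^{-n}\la h\vartheta\ra^{-n}\qquad\text{for some $\mathsf b$ with }\|\mathsf b\|_{L^2}\le1 .
\]
Call $F$ \emph{oscillatory} if its $\vartheta$-frequencies lie in $1/2\le|k|\le3$. On oscillatory functions, $\partial_\vartheta^{-1}$ preserves $\cO(m)$.

The paraxial operator of the guide is $\mathcal P=\sL+c\Omega(\frac12\partial_\vartheta^{-1}\Delta_Y+\sV\partial_\vartheta)$. Let $L_0=1$, $L_1=1-x$, and $L_2=1-2x+x^2/2$ be the first Laguerre polynomials. For $k>0$ put
\[
\phi_{n,k}=\varrho^{-1}e^{-\ii(2n+1)\varphi}L_n\Big(\frac{k|Y|^2}{\varrho^2}\Big)\exp\Big(-\frac{k|Y|^2}{2\varrho^2}+\frac{\ii k\varrho'|Y|^2}{2\varrho}\Big).
\]
These are the lens transforms of the radial states of the harmonic oscillator. They solve $\ii\partial_s\phi=-\frac1{2k}\Delta_Y\phi+k\sV\phi$, which means that $\mathcal P(e^{\ii k\vartheta}\phi_{n,k})=0$. The identity $2L_1(x)^2=L_0(2x)+L_2(2x)$ gives
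\begin{equation}\label{E:Square}
\phi_{1,1}^2=\tfrac12\varrho^{-1}\big(e^{-5\ii\varphi}\phi_{0,2}+e^{-\ii\varphi}\phi_{2,2}\big).
\end{equation}
The mean of $\varrho^{-1}e^{-\ii j\varphi}$ in $s$ is
\begin{equation}\label{E:Mean}
\frac1{9\pi}\int_0^{2\pi}(2+\cos3\varphi)e^{-\ii j\varphi}d\varphi=\begin{cases}0,&j=1,5,\\1/9,&j=3.\end{cases}
\end{equation}
Thus $\phi_{1,1}$ has nonzero mean on the axis $Y=0$, while its square is non-resonant. This is the reason for our choice of $\varrho$. For $j=1,5$, let $\mathsf c_j(s)$ be a periodic primitive of $\varrho^{-1}e^{-\ii j\varphi}$.

Choose a real Schwartz function $f$ with $f(0)=1$ and $\hat f\in C_c^\infty(\bR)$. Put
\[
\Theta_{n,k}[f]=\frac1{2\pi}\int\hat f(q)e^{\ii(k+hq)\vartheta}\phi_{n,k+hq}\,dq=f(h\vartheta)e^{\ii k\vartheta}\phi_{n,k}+\cO(h),
\]
so that $\mathcal P\Theta_{n,k}[f]=0$. Let $\mathsf A(t)=\kappa e^{-\gamma t}/\Gamma$, where $\kappa>0$ is a large constant independent of $\lambda$, and $\gamma\in\bR$ is specified below. Define $\Phi=\Phi_1+\Phi_2$ and $\mathsf Q$ by
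\begin{align*}
\Phi_1&=\mathsf A\re\big(\ii\Theta_{1,1}[f]\big),\\
\Phi_2&=\frac{\Gamma\mathsf A^2}{4c\Omega}\re\big(\ii\mathsf c_5\Theta_{0,2}[f^2]+\ii\mathsf c_1\Theta_{2,2}[f^2]\big),\\
\mathsf Q&=-\frac{\mathsf A^2}4\re\big(\ii\mathsf c_5'\Theta_{0,2}[f^2]+\ii\mathsf c_1'\Theta_{2,2}[f^2]\big).
\end{align*}
These functions are oscillatory and have Gaussian decay in $Y$. Since $\partial_\vartheta|\Theta_{1,1}[f]|^2=\cO(h)$, identity \eqref{E:Square} gives
\begin{equation}\label{E:Profile}
\Phi\,\partial_\vartheta\Phi=\mathsf Q+\cO(h),\qquad(\mathcal P+\gamma)\Phi+\Gamma\mathsf Q=\cO(\Omega^{-1}).
\end{equation}

We now pass from the profile to the system. Write $M(U;\varsigma,\eta)$ for the value of $M$ on $\varsigma\,dt+\eta\cdot dy+dz$, and let $M_0=M(0;0,0)$. Since $\beta_+\neq\beta_0$ at $\bar\varepsilon$, the root $\varsigma=0$ is simple. So near the origin there are smooth vectors $\be(U,\eta)$ and $\bn(U,\varsigma,\eta)$, with the last component of $\be$ equal to $1$, such that
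\begin{equation}\label{E:Factor}
M(U;\varsigma,\eta)\be(U,\eta)=\big(\varsigma+a_+(U,(\eta,1))-c\big)\bn(U,\varsigma,\eta).
\end{equation}
Moreover $\be(0,0)=\be_+$, and $\bn_0=\bn(0,0,0)=\partial_\varsigma M\,\be_+$ is not in the range of $M_0$. Let $l$ be the left null vector of $M_0$ with $l\bn_0=1$. Put $\bn_1=\partial_UE^z(0)\be_+$ and $\bn_2=(\be_+\cdot\partial_UM)\be_+$, and set $\gamma=l\bn_1$. Differentiating \eqref{E:Factor} in $U$ gives $l\bn_2=\Gamma$.

Give weight $1$ to $\eta$ and weight $2$ to $U$ and $\varsigma$. Up to weight $2$, the right side of \eqref{E:Factor} is $(\varsigma+\frac c2|\eta|^2+\ell\cdot U)\bn_0$. Let $\be^{(2)}$ be the Taylor polynomial of $\be$ up to weight $2$. With $W$ from Lemma \ref{L:Guide}, set
\begin{gather*}
v=\lambda^{-1}\be^{(2)}(W^\flat,\partial_y\partial_z^{-1})\Phi+\lambda^{-2}v',\\
M_0v'=-\partial_\vartheta^{-1}\big[(\bn_1-\gamma\bn_0)\Phi+(\bn_2-\Gamma\bn_0)\mathsf Q\big].
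\end{gather*}
The last equation has a symmetric solution, linear in its right side, because $l$ annihilates both constant vectors.

\begin{lemma}\label{L:Packet}
For large $\lambda$ there is a smooth symmetric solution $U^\lambda$ of \eqref{E:Sys} on $[0,t_0]$, with data supported in $|x|\le1$, such that $\|Z^\lambda(0)\|_r+\|U^\lambda\|_{L^\infty}\to0$ and
\[
U^\lambda=W+\lambda^{-1}\Phi_1\be_++\mathsf E,\qquad\lambda\|\mathsf E\|_{L^2L^\infty}+\|\partial\mathsf E\|_{L^2L^\infty}\to0 .
\]
\end{lemma}

\begin{proof}
We have $\|\partial^kW\|_{L^2L^\infty}\lessapprox\iota^2\mu^k$. By Sobolev embedding, also $\|\partial^kW\|_{L^\infty}\lessapprox\mu^{k+3/2-r_*}\le\iota\mu^k$. Put
\[
\cF_*^\alpha=A^{\alpha\beta}(W^\flat)\partial_\beta v+\partial_UE^\alpha(0)v+\lambda^{-1}\big(\be_+\cdot\partial_UA^{\alpha z}(0)\big)\be_+\mathsf Q .
\]
Taylor's formula and the first relation in \eqref{E:Profile} give
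\[
\cF^\alpha(W+v)-\cF^\alpha(W)=\cF_*^\alpha+\cO(h/\lambda).
\]
Indeed, replacing $W$ by $W^\flat$ costs $|z|\|\partial W\|_{L^\infty_x}|\partial v|=\cO(\iota^3/h)$. The terms $v\,\partial W$ are $\cO(\iota^3)$, and replacing $\Phi\partial_\vartheta\Phi$ by $\mathsf Q$ costs $\cO(h/\lambda)$. All other omitted terms are $\cO(\iota/\lambda)$.

On $\Phi$, the operators $\partial_z,\partial_y,\sL$ have sizes $\lambda,\lambda\iota,\lambda\iota^2$. So in $\partial_\alpha\cF_*^\alpha$, the terms of weight at least $3$ are $\cO(\lambda\iota^3)$, as are those in which a derivative falls on $W^\flat$. By \eqref{E:Factor} and the definition of $v'$,
\[
\partial_\alpha\cF_*^\alpha=\bn_0\,\partial_\vartheta\Big[\Big(\sL+\frac{c\Omega}2\partial_\vartheta^{-1}\Delta_Y+\lambda\,\ell\cdot W^\flat\partial_\vartheta+\gamma\Big)\Phi+\Gamma\mathsf Q\Big]+\cO(\lambda\iota^3).
\]
By Lemma \ref{L:Guide}, and by Gaussian decay for $|Y|\ge\log\lambda$, we may replace $\lambda\,\ell\cdot W^\flat$ by $c\Omega\sV$. Then \eqref{E:Profile} shows that $\partial_\alpha\cF_*^\alpha=\cO(h)$. This function is oscillatory, so it is the $z$-derivative of a function that is $\cO(h/\lambda)$.

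Cutting off to $|x|\le1$ causes errors $O(\lambda^{-\infty})$. We obtain a symmetric approximate solution $\bar U=W+v$ whose error $G$ is symmetric, is supported in $|x|\le1$, and belongs to $\cO(h/\lambda)+\mathcal G(\lambda^{-3})$. The packet occupies a volume $(h\lambda\mu^2)^{-1}$, and $\lambda^{-3/2}\mu^{-1}=\lambda^{-r_*}$. Hence
\[
\|\partial^kG\|_{L^2L^2}\lessapprox h^{1/2}\lambda^{k-r_*},\qquad\|\partial^kv\|_{L^\infty L^2}\lessapprox h^{-1/2}\lambda^{k-r_*}.
\]
Sobolev embedding in time gives $\|G\|_{L^\infty H^k}\lesssim\lambda^{k+1/2-r_*}$. It follows that
\[
\|\bar Z(0)\|_r\lessapprox\mu^{r-r_*}+h^{-1/2}\lambda^{r-r_*},
\]
which is a negative power of $\lambda$. Finally, $\lambda|v|+|\partial v|\lesssim1$. Lemma \ref{L:Stab}, with $Z(0)=\bar Z(0)$ and $\delta/2$ in place of $\delta$, gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{T:IP}}
\emph{Step 1: growth of frequency.} Let $(x(t),\xi(t))$ be the bicharacteristic of $a_+(U^\lambda,\xi)$ that starts at $(0,e_3)$. By symmetry it stays on the axis, with $\hat\xi=e_3$. Since $\sV=0$ on the axis, Lemmas \ref{L:Guide} and \ref{L:Packet} show that along this curve, as long as $|\vartheta|\le1$,
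\begin{equation}\label{E:Ray}
\dot\vartheta=\Gamma\Phi_1+o(1),\qquad\partial U^\lambda=\partial_\vartheta\Phi_1\,dz\otimes\be_++o(1),\qquad\frac d{dt}\log|\xi|=-\Gamma\partial_\vartheta\Phi_1+o(1).
\end{equation}
The errors are measured in $L^1(dt)$. On this part of the axis,
\[
\Gamma\Phi_1=\kappa e^{-\gamma t}\re\big(\ii e^{\ii\vartheta}\varrho^{-1}e^{-3\ii\varphi}\big)+o(1),
\]
and this relation may be differentiated in $\vartheta$. Since $\dot\vartheta$ is bounded in $L^1$, integration by parts replaces $\varrho^{-1}e^{-3\ii\varphi}$ by its mean \eqref{E:Mean} in time integrals, with error $O(1/\Omega)$. Hence
\[
\vartheta(t)=-\frac\kappa9\int_0^te^{-\gamma t'}\sin\vartheta\,dt'+o(1),
\]
and $\vartheta\to0$ uniformly on $[0,t_0]$ by Gr\"onwall's inequality. In the same way,
\begin{equation}\label{E:K}
-\int_0^{t_0}\Gamma\partial_\vartheta\Phi_1\,dt\to K:=\frac\kappa9\int_0^{t_0}e^{-\gamma t}dt,\qquad|\xi(t_0)|\to e^K .
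\end{equation}

\emph{Step 2: the linearized equation.} Fix $\lambda$ large. Since $U^\lambda$ is uniformly small, $a_+$ is a simple eigenvalue of $\mathcal A$. In the variable $Z$, the linearization of \eqref{E:Sys} at $U^\lambda$ is a classical pseudodifferential system with smooth coefficients. Its principal symbol is $\mathcal A$, and its symbol of order zero is affine in $\partial U^\lambda$. Take the data
\[
(\psi,\mathsf p)(0)=N^{-r}\re\big(e^{\ii Nx_3}\chi_3(x)(\mathbf z_1,N\mathbf z_2)\big).
\]
Here $(\mathbf z_1,\mathbf z_2)(x)$ is a smooth unit vector in the range of $\pi_{a_+}(U^\lambda(0,x),e_3)$, and $\chi_3$ is a bump function supported near $0$, with $\|\chi_3\|_0=\delta_1$.

We use two standard facts \cite[Chapters VIII and IX]{Taylor81}: a simple eigenvalue decouples from the system modulo smoothing operators, and the resulting scalar equation obeys Egorov's theorem. They give the following in the limit in which first $N\to\infty$ and then $\operatorname{supp}\chi_3$ shrinks to $0$. The linearized solution $Z_{\rm lin}(t)$ concentrates in $L^2$ at $(x(t),\pm N\xi(t))$, and its $L^2$ norm is multiplied by $\exp\int_0^t\mathsf k(U^\lambda,\partial U^\lambda,\hat\xi)\,dt'$. The rate $\mathsf k$ comes from the subprincipal symbol of the scalar equation. It is a smooth function determined by $A^{\alpha\beta}$ and $E^\alpha$, it is affine in $\partial U$, and its linear part does not involve $E^\alpha$.

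By \eqref{E:Ray}, we need this linear part only at $(0,dz\otimes\be_+,e_3)$. The derivation of $\mathsf k$ does not use that the background is a solution. We may therefore compute on the background $U=z\be_+$, with $E^\alpha=0$, where the linearized equation is
\[
\partial_\alpha\big(A^{\alpha\beta}\partial_\beta\psi+(\psi\cdot\partial_UA^{\alpha z})\be_+\big)=0 .
\]
Insert $\psi=(\mathsf a(t,z)\be(U,0)+O(1/N))e^{\ii NS(t,z)}$. On $z=0$ the eikonal equation gives $\sL S=0$, and $k=\partial_zS$ satisfies $\dot k=-\Gamma k$. Apply $l$ to the terms of order $N$ on $z=0$. The mixed derivatives give $\frac d{dt}(k\mathsf a)$. Each of the two terms containing $\partial_UA^{zz}$ gives $\Gamma k\mathsf a$, and the other terms vanish. Thus $\frac d{dt}(k\mathsf a)=-2\Gamma k\mathsf a$, that is, $\dot{\mathsf a}=-\Gamma\mathsf a$. Since the rays separate at rate $\Gamma$, the $L^2$ norm grows at rate $-\Gamma/2$.

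By \eqref{E:Ray} and \eqref{E:K}, it follows that $\int_0^{t_0}\mathsf k\,dt\ge K/2-C$ for large $\lambda$, with $C$ independent of $\kappa$. Therefore, if $\operatorname{supp}\chi_3$ is small and $N$ is large,
\begin{equation}\label{E:Growth}
\|Z_{\rm lin}(0)\|_r\le C\delta_1,\qquad\big\|\mathbf 1_{\{|D|\ge Ne^K/2\}}Z_{\rm lin}(t_0)\big\|_0\ge C^{-1}\delta_1e^{K/2}N^{-r},
\end{equation}
with $C$ independent of $\kappa$, $\lambda$, and $\delta_1$.

\emph{Step 3: the nonlinear equation.} Let $U$ have data $Z^\lambda(0)+Z_{\rm lin}(0)$. Apply Lemma \ref{L:Stab} with $N$ in place of $\lambda$, and with $\Omega=1$, $\bar U=W=U^\lambda$, $G=0$, and $\delta=r-2>0$. For large $N$, the solution exists on $[0,t_0]$, and $\psi=U-U^\lambda$ satisfies
\[
\|\psi\|_{L^\infty L^2}=O(N^{-r}),\qquad\|\psi\|_{L^\infty}+\|\partial\psi\|_{L^2L^\infty}\to0 .
\]
Thus $\psi$ solves the linearized equation up to a flux of size $|\psi|(|\psi|+|\partial\psi|)$, which is $o(N^{-r})$ in $L^1L^2$. By \eqref{E:En}, $\|Z-Z^\lambda-Z_{\rm lin}\|_{L^\infty L^2}=o(N^{-r})$. Combining this with \eqref{E:Growth},
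\[
\|Z(t_0)-Z^\lambda(t_0)\|_r\ge C^{-1}\delta_1e^{(r+1/2)K}.
\]
Choose $\delta_1$ small, then $\kappa$ (and so $K$) large, then $\lambda$, $\chi_3$, and $N$, in this order. Both $U$ and $U^\lambda$ then have data of norm at most $\delta_0$, and one of them has norm at least $1/\delta_0$ at time $t_0$. Both are uniformly small, so Lemma \ref{L:Smooth} shows that they are supported in $|x|\le2$ when $t_0$ is small.\qed

\end{document}
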